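\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{D}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}

\begin{document}
\title{Sums of small sets in Gaussian spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the solution of Talagrand's convexity problem to sets of arbitrarily small Gaussian measure, with a number of summands that depends neither on the dimension nor on the measure. If $A\subset\R^n$ has Gaussian measure at least $e^{-d}$, then the sum of a universal number of copies of $A$ contains a translate of a convex set which has Gaussian measure at least $\frac12$ in a subspace of codimension $d^{O(1)}$. If $A$ is balanced, such a sum contains a convex body of measure $\exp(-d^{O(1)})$. This is a Gaussian counterpart of the Bogolyubov--Sanders theorem. We also show that the codimension cannot be linear in $d$.
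\end{abstract}

\section*{Introduction}

Write $\gamma_n$ for the standard Gaussian measure on $\R^n$, and $A_{(q)}$ for the Minkowski sum of $q$ copies of a set $A$. M. Talagrand asked in \cite{Tal95} whether a bounded number of additions always produces a large convex set out of a set of large measure. A. Song \cite{Son26} turned this into a question about sums of Gaussian vectors. D. M. Hua, A. Song and S. Tudose \cite{HST26} then answered it: if $A$ is closed and $\gamma_n(A)>\frac56$, then $A_{(12)}$ contains a convex body of measure at least $\frac12$.

That proof passes through a union bound, which needs $A$ to fill most of the space. The title of \cite{Tal95}, however, asks about \emph{all sets of positive measure}. This leads us to the following question. As in \cite{Tal95}, a set $A$ is \emph{balanced} if $\lambda A\subset A$ whenever $|\lambda|\le1$.

\begin{prob}[Convexity at small measure]\label{prob}
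Is there a universal integer $q$ with the following property? For each $\alpha>0$ there is $c(\alpha)>0$ such that, in any dimension, if $A$ is balanced and $\gamma_n(A)\ge\alpha$, then $A_{(q)}$ contains a convex body of measure at least $c(\alpha)$.
\end{prob}

One can apply \cite{HST26} after enlarging $A$ by repeated addition. This takes at least about $1/\alpha$ summands, as a slab shows. Scaling the resulting convex body back down may cost a factor which is exponential in $n$. Our main result avoids both losses, and it needs no assumption on the shape of $A$. We write $\gamma_H$ for the standard Gaussian measure on a subspace $H$.

\begin{thm}[Gaussian Bogolyubov theorem]\label{main}
There are a universal integer $q$ and a universal constant $C$ such that the following holds. Let $n\ge1$, $d\ge2$, and let $A\subset\R^n$ be a Borel set with $\gamma_n(A)\ge e^{-d}$. Then there are a linear subspace $H$ of codimension at most $d^C$, a symmetric compact convex set $K\subset H$ and a point $x\in\R^n$ with
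$$\gamma_H(K)\ge\frac12\quad\text{and}\quad x+K\subset\underbrace{A+\cdots+A}_{q\ \mathrm{times}}.$$
\end{thm}

The shape of this bound is the right one. Proposition \ref{cube} shows that, whatever $q$ is, the codimension has to be at least $d^{1+c/q^2}$ for some sets. We do not determine the best exponent.

\subsection*{Sums of balanced sets}
Theorem \ref{main} answers Problem \ref{prob} with a quasi-polynomial bound.

\begin{cor}[Balanced sets]\label{balanced}
There are universal constants $q,C$ such that if $d\ge2$ and $A\subset\R^n$ is a balanced Borel set with $\gamma_n(A)\ge e^{-d}$, then $A_{(q)}$ contains a symmetric convex body $K$ with
$$\gamma_n(K)\ge\exp(-d^C).$$
\end{cor}

As the dimension plays no role, we can let it tend to infinity. Let $\gamma_\infty$ be the product Gaussian measure on $\R^{\mathbb N}$.

\begin{cor}[Sets of positive measure]\label{infinite}
There is a universal integer $q$ such that, for every compact balanced set $A\subset\R^{\mathbb N}$ with $\gamma_\infty(A)>0$, the sum $A_{(q)}$ contains a compact convex set of positive measure.
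\end{cor}

\subsection*{Balls in sums of small sets}
For $k\ge1$, put $A_{[k]}:=A_{(k)}-A_{(k)}$. A step toward Theorem \ref{main} is a dimension-free version of the Steinhaus theorem.

\begin{thm}[Large ball]\label{ball}
There is a universal constant $C$ such that if $d\ge2$ and $A\subset\R^n$ is compact with $\gamma_n(A)\ge e^{-d}$, then for some subspace $H$ of codimension at most $d^C$,
$$B(0,d^{-C})\cap H\subset A_{[6]}.$$
\end{thm}

\subsection*{Background and context}
On the Gaussian side, O. Mazhar \cite{Maz26} showed that $A+A+A$ itself contains a convex set of measure $\frac12$ when $\gamma_n(A)>\frac23$, and gave a constructive version of the theorem of \cite{HST26}. We know of no earlier dimension-free convexity theorem for sets of small measure with a universal number of summands.

On the additive side, Bogolyubov's lemma \cite{Bog39} says that if $A\subset\mathbb F_2^n$ has density $e^{-d}$, then $A_{(4)}$ contains a subspace whose codimension depends only on $d$. T. Sanders \cite{San12} obtained codimension $O(d^4)$, using the almost-periodicity method of E. Croot and O. Sisask \cite{CS10} and a lemma of M.-C. Chang \cite{Cha02}. The exponent was recently lowered to $3$ \cite{Fei26,HKL26}, and to $2$ with more summands \cite{HKL26,PRS26}. A likeness between Bogolyubov's lemma and sums of large Gaussian sets was pointed out in \cite{Son26}.

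The theorems on groups do not transfer directly to $\gamma_n$. A ball of measure $\frac12$ has doubling constant $2^n$, and $\gamma_n$ is only stable under translations of length $O(1)$, while its typical points have length $\sqrt n$.

\subsection*{Overview}
Section \ref{fine} proves Theorem \ref{ball}. Croot--Sisask sampling and Chang's argument give many almost-periods inside any subspace of small dimension. We use them to inflate a ball by a constant factor at a time, so the number of steps is the logarithm of the inverse of the initial radius. To make that radius independent of $n$, we cut the spectral measure of $A$ into tight clusters and locate each cluster by a theorem of N. Kalton.

Section \ref{coarse} passes from short vectors to vectors of length $\sqrt d$. After a translation of $A$, a Gaussian vector differs from a point of $A$ by a subgaussian error $h$ of that length. Suppose that the covariance of $h$ is very small. We show that the sum of many independent copies of $h$ is still close to a vector dominated by a single Gaussian (Lemma \ref{super}). By \cite{HST26}, that sum lies near $A+A+A$. A Lipschitz function of many nearly orthogonal inputs hardly depends on a typical one of them, and this places a single copy of $h$ very close to a bounded sum (Lemma \ref{absorb}).

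Section \ref{end} removes the directions where the covariance is not small, and corrects the remaining error with Theorem \ref{ball}.

\subsection{Conventions and notations}
The letters $c,C$ denote positive universal constants which may change from line to line, and $G$ is a standard Gaussian vector. The closed Euclidean ball of radius $r$ about $0$ is $B(0,r)$. The set $A_{[k]}$ does not change when $A$ is translated, and $mA_{[k]}\subset A_{[mk]}$ for integers $m\ge1$.

A random vector $X$, centered or not, is \emph{$1$-subgaussian} if $\PP[|\langle X,v\rangle|\ge t]\le2e^{-t^2/2}$ for all unit vectors $v$ and all $t>0$. A density $e^{-U}$ is \emph{$\kappa$-uniformly log-concave} if $U(x)-\kappa\|x\|^2/2$ is convex. We write $X\preceq Y$ for the convex order. By Strassen's theorem, it means that $\E[Y|X]=X$ in some coupling. We write $\Ent(Y)$ for the relative entropy of the law of $Y$ with respect to the standard Gaussian measure, and $W_2$ for the quadratic Wasserstein distance.

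For a Borel set $B$ and $w\in\R^n$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{shift}
e^{-\|w\|^2}\gamma_n(B)^2\le\gamma_n(B-w)\le e^{\|w\|^2/2}\gamma_n(B)^{1/2}.
\end{equation}
We also use Talagrand's inequality $W_2^2(Y,G)\le2\Ent(Y)$ \cite{Tal96}, and Gaussian concentration \cite{Led01} in the form
\begin{equation}\label{conc}
\gamma_n(B)\ge e^{-d}\quad\Longrightarrow\quad\PP\big[\dist(G,B)>\sqrt{2d}+t\big]\le e^{-t^2/2}.
\end{equation}

\section{How large a ball does a sum contain?}\label{fine}

Throughout this section, $d\ge2$ and $A\subset\R^n$ is compact with $\gamma_n(A)\ge e^{-d}$. Let $Y$ be a standard Gaussian vector conditioned to lie in $A$, and set
$$F(x):=\PP[x-Y\in A-A],\qquad\Phi(x):=\E F(Y+x).$$
Then $F=1$ on $A$ and $\Phi(0)=1$. Moreover,
\begin{equation}\label{crit}
v\in A_{[2]}\quad\text{if }\Phi(v)>0,\text{ or if }F(a+v)>0\text{ for some }a\in A.
\end{equation}

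\subsection{A Fourier representation}
Let $\varphi$ be the density of $\gamma_n$, and let $\psi:=\mathbf 1_A\sqrt\varphi/\gamma_n(A)$. We use the unitary Fourier transform. The measure $\sigma:=|\hat\psi(\xi)|^2d\xi$ has total mass $1/\gamma_n(A)\le e^d$. For $x\in\R^n$, put $\chi_x(y):=\mathbf 1_{A-A}(x-y)\sqrt{\varphi(y)}$, so that $\|\chi_x\|_2\le1$. Define
$$\Psi_x(t):=\int\chi_x(y)\psi(y+t)\,dy=\int e^{i\langle\xi,t\rangle}d\sigma_x(\xi),\qquad\sigma_x:=\hat\psi\,\overline{\hat\chi_x}\,d\xi.$$
The total variation of $\sigma_x$ is at most $e^{d/2}$.

\begin{lem}[Short translations]\label{short}
If $\|t\|\le d^{-1/2}$, then $|\Psi_x(t)-F(x+t)|\le C\sqrt d\,\|t\|$ for all $x$.
\end{lem}
\begin{proof}
A change of variables gives
$$\Psi_x(t)=\E\big[\mathbf 1_{A-A}(x+t-Y)\,e^{\langle Y,t\rangle/2-\|t\|^2/4}\big].$$
By H\"older's inequality, the error is at most $\gamma_n(A)^{-1/d}\le e$ times the $L^d$ norm of $e^{\langle G,t\rangle/2-\|t\|^2/4}-1$. This norm is at most $C\sqrt d\,\|t\|$, since $|e^z-1|\le|z|e^{|z|}$.
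\end{proof}

\subsection{A first ball}
We need the fact that Hilbert space is a $K$-space.

\begin{thm}[\cite{Kal78}]\label{kalton}
Let $m:\R^n\to\R$ satisfy $m(\lambda v)=\lambda m(v)$ for all real $\lambda$, and
$$|m(v+v')-m(v)-m(v')|\le\|v\|+\|v'\|.$$
Then there is $\xi\in\R^n$ with $|m(v)-\langle\xi,v\rangle|\le C\|v\|$ for all $v$, where $C$ is universal.
\end{thm}

The cutting procedure in the next proof resembles the filters used for list-decodable mean estimation \cite{DKS18}.

\begin{lem}[Exponential bounds]\label{first}
There is a subspace $W$ of dimension at most $e^{Cd}$ such that $B(0,e^{-Cd})\cap W^\perp\subset A_{[2]}$.
\end{lem}
\begin{proof}
Let $\theta:=e^{-C_1d}$, where $C_1$ is a large constant. Put
$$N:=e^d/\theta,\qquad s:=\theta/N,\qquad R:=1/(s\theta),\qquad R_1:=R\,(e^dN/\theta+1).$$

We cut frequency space into pieces, starting from the single piece $\R^n$. Suppose that for some piece $\Omega$, some unit vector $u$ and some real $a$, both sets
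$$\Omega\cap\{\langle\xi,u\rangle\le a\}\quad\text{and}\quad\Omega\cap\{\langle\xi,u\rangle\ge a+R_1\}$$
have $\sigma$-mass at least $\theta$. Between the two half-spaces there is a parallel slab of width $R$ and mass at most $\theta/N$. Discard the part of $\Omega$ in this slab, and replace $\Omega$ by its two remaining parts.

Every piece has mass at least $\theta$. So the process stops with at most $N$ pieces, and the total discarded mass is at most $\theta$. Let $V$ be the span of the vectors $u$ that were used. Then $\dim V\le N$, and points in different pieces have projections to $V$ at distance at least $R$.

Consider a final piece $\Omega$ with $\sigma(\Omega)\ge10\theta$. Let $m(v)$ be the midpoint of the interval of medians of $\langle\xi,v\rangle$ under $\sigma|_\Omega$. The measure $\sigma$ has a density and $\Omega$ cannot be cut. Hence all but $2\theta$ of its mass has $\langle\xi,v\rangle$ in an interval of length $R_1\|v\|$, and
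$$\sigma\{\xi\in\Omega;\ |\langle\xi,v\rangle-m(v)|>R_1\|v\|\}\le2\theta.$$
Given $v$ and $v'$, some $\xi\in\Omega$ avoids the three exceptional sets of $v$, $v'$ and $v+v'$. Therefore Theorem \ref{kalton} applies to $m/(2R_1)$. It gives $\xi_\Omega$ with $|m(v)-\langle\xi_\Omega,v\rangle|\le CR_1\|v\|$ for all $v$. Let $W$ be the span of these vectors $\xi_\Omega$, so that $\dim W\le N$.

Fix $v\perp W$ with $\|v\|\le\theta/R_1$. For every final piece $\Omega$, whatever its mass, the set $\Omega':=\{\xi\in\Omega;\ |\langle\xi,v\rangle|>C\theta\}$ has mass at most $10\theta$. Let $t$ be Gaussian in $V$ with covariance $s^2\Id$, fix $x\in\R^n$, and write
$$\Psi_x(t+v)-\Psi_x(t)=\int e^{i\langle\xi,t\rangle}(e^{i\langle\xi,v\rangle}-1)\,d\sigma_x(\xi).$$
The discarded set contributes at most $2\sqrt\theta$. The sets $\Omega\setminus\Omega'$ together contribute at most $C\theta e^{d/2}$. By the separation of the pieces, the contribution of the union of the sets $\Omega'$ has second moment at most
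$$4\sum_\Omega|\sigma_x|(\Omega')^2+4e^de^{-s^2R^2/2}\le40\theta\sum_\Omega\int_{\Omega'}|\hat\chi_x|^2+4e^{d-1/(2\theta^2)}\le C\theta.$$
Thus $\E|\Psi_x(t+v)-\Psi_x(t)|^2\le C\theta$. Also $\E\|t\|^2\le\theta^2$. Lemma \ref{short} and Markov's inequality now give, for each $x$,
$$\PP\big[|F(x+t+v)-F(x+t)|>\tfrac12\big]\le C\theta.$$
Take $x=G$ independent of $t$. By \eqref{shift}, $\PP[G+t\in A]\ge\frac12e^{-2d-1}$, which exceeds $C\theta$ when $C_1$ is large. So some $a\in A$ has $F(a+v)\ge\frac12$, and $v\in A_{[2]}$ by \eqref{crit}. Both $N$ and $R_1/\theta$ are at most $e^{Cd}$.
\end{proof}

\subsection{Almost-periods in subspaces}
Call $g\in\R^n$ an \emph{$\varepsilon$-period} if $|\Phi(w+g)-\Phi(w)|\le\varepsilon$ for all $w\in B(0,1)$. The next lemma follows the scheme of \cite{CS10,San12}. What matters for us is that the codimension does not depend on $m$ and that the radius is polynomial.

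\begin{lem}[Local periods]\label{local}
For $\varepsilon\in(0,\frac12]$ there is an integer $r\le(d/\varepsilon)^C$ with the following property. Let $m\ge1$, and let $L:\R^m\to\R^n$ be linear with $\|L\|\le(\varepsilon/(dm))^C$. Then there is a subspace $V\subset\R^m$ of codimension at most $r$ such that $Lv$ is an $\varepsilon$-period for all $v\in V$ with $\|v\|\le1$.
\end{lem}
\begin{proof}
With $C_1$ a large constant, set
$$\ell:=\lceil C_1d/\varepsilon\rceil,\quad\eta:=\frac{\varepsilon}{100\ell},\quad k:=\lceil C_1d/\eta^3\rceil,\quad r:=\lceil16(2kd+4)\rceil+1,$$
and let $a:=\varepsilon/(100\ell^2)$ and $S:=\sqrt r/a$. Since $\|L\|$ is small, we may assume that
\begin{equation}\label{smallL}
\|Lu\|\le\frac{\varepsilon}{C_1\sqrt{kd}}\quad\text{whenever }\|u\|\le4\ell S\sqrt m+1/a.
\end{equation}

\emph{Sampling.} For $y=(y_1,\dots,y_k)\in(\R^n)^k$, let
$$F_y(x):=\frac1k\sum_{i=1}^k\mathbf 1_{A-A}(x-y_i),\qquad\Phi_y(x):=\E F_y(Y+x).$$
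Call $y$ good if the set $\{|F_y-F|>\eta\}$ has Gaussian measure at most $4e^{-2k\eta^2}$. By the inequalities of Hoeffding and Markov, $k$ independent copies of $Y$ form a good tuple with probability at least $\frac12$. So the good tuples have $\gamma_{nk}$-measure at least $\frac12e^{-kd}$. If $y$ is good and $\|x\|\le3$, then \eqref{shift} gives
$$|\Phi_y(x)-\Phi(x)|\le\eta+2e^{d+9/2-k\eta^2}\le2\eta.$$

Write $y+t$ for $(y_1+t,\dots,y_k+t)$, and let $\rho$ be the Gaussian measure $\mathcal N(0,S^2\Id)$ on $\R^m$. By \eqref{shift}, \eqref{smallL} and Fubini's theorem, there is a tuple $y$ such that
$$T:=\{u\in\R^m;\ \|u\|\le2S\sqrt m\text{ and }y+Lu\text{ is good}\}$$
has $\rho(T)\ge\frac34\cdot\frac1{4e}e^{-2kd}\ge e^{-2kd-3}$. Note that $\Phi_{y+Lu}(x+Lu-Lu')=\Phi_{y+Lu'}(x)$. For $u,u'\in T$, it follows that $\Phi(x+Lu-Lu')$ is within $4\eta$ of $\Phi(x)$, as long as both points lie in $B(0,3)$.

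Let $\rho_T$ be $\rho$ conditioned on $T$, and let $\phi$ be its characteristic function. Let $\mu$ be the law of $\sum_{j\le\ell}(u_j-u_j')$, where all the $u_j,u'_j$ are independent with law $\rho_T$. The characteristic function of $\mu$ is $|\phi|^{2\ell}$, and
\begin{equation}\label{smooth}
\Big|\Phi(x)-\int\Phi(x+Lu)\,d\mu(u)\Big|\le4\ell\eta\quad\text{for }\|x\|\le2.
\end{equation}

\emph{The large spectrum.} Suppose that $\zeta_1,\dots,\zeta_r\in\R^m$ satisfy $|\phi(\zeta_j)|\ge\frac12$, and that each is at distance at least $a$ from the span of the earlier ones. Following \cite{Cha02}, consider the Riesz product
$$P(u):=\prod_{j=1}^r\Big(1+\tfrac14\cos\big(\langle\zeta_j,u\rangle-\arg\phi(\zeta_j)\big)\Big).$$
Each nonconstant term in its expansion has a frequency of norm at least $a$. So
$$\int P\,d\rho\le1+(5/4)^re^{-S^2a^2/2}=1+(5/4)^re^{-r/2}\le2.$$
Since $\log(1+z)\ge z-z^2$ for $|z|\le\frac14$, Jensen's inequality gives
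$$\frac r{16}\le\int\log P\,d\rho_T\le\log\frac2{\rho(T)}\le2kd+4.$$
This contradicts the choice of $r$. Hence $\{|\phi|\ge\frac12\}$ lies within distance $a$ of a subspace of dimension less than $r$. Let $V$ be the orthogonal complement of that subspace.

\emph{Conclusion.} Fix $v\in V$ with $\|v\|\le1$, and fix $w\in B(0,1)$. The function $\Psi(t):=\E\Psi_{Y+w}(t)$ is the Fourier transform of a measure $\sigma'$ of total variation at most $e^{d/2}$. For real $s$, put
$$g(s):=\int\Psi(L(sv+u))\,d\mu(u)=\int e^{is\langle L^T\xi,v\rangle}|\phi(L^T\xi)|^{2\ell}\,d\sigma'(\xi).$$
Lemma \ref{short}, \eqref{smallL} and \eqref{smooth} show that $|g|\le2$ on $[-1/a,1/a]$, and that
$$|g(s)-\Phi(w+sLv)|\le\varepsilon/10\quad\text{for }s\in\{0,1\}.$$
Where $|\langle L^T\xi,v\rangle|>a$, we have $|\phi(L^T\xi)|^{2\ell}\le4^{-\ell}$. Elsewhere, we replace the exponential by its Taylor polynomial of degree $\ell-1$. Thus on $[-1/a,1/a]$, the function $g$ is within $e^{d/2}(4^{-\ell}+1/\ell!)\le\varepsilon/100$ of a real polynomial $p$ of degree less than $\ell$. Markov's inequality for polynomials gives $|p'|\le3\ell^2a$ on this interval. So $|g(1)-g(0)|\le\varepsilon/10$, and $Lv$ is an $\varepsilon$-period.
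\end{proof}

\subsection{Inflating the ball}

\begin{proof}[Proof of Theorem \ref{ball}]
Take $W$ from Lemma \ref{first}. Apply Lemma \ref{local} with $\varepsilon=\frac12$, $m=\dim W$, and $L$ a multiple of an isometry onto $W$. By \eqref{crit}, we obtain a subspace $W'\subset W$, of codimension at most $d^C$ in $W$, with $B(0,e^{-Cd})\cap W'\subset A_{[2]}$. So for $H':=W^\perp\oplus W'$ and some positive integer $J\le Cd$,
\begin{equation}\label{start}
B(0,4^{-J})\cap H'\subset A_{[4]}.
\end{equation}

Now let $\varepsilon:=1/(2J)$, take the corresponding $r$ in Lemma \ref{local}, and put $m:=64r$. Let $\lambda\in[d^{-C},\frac12]$ be a bound on $\|L\|$ under which that lemma applies. We construct Euclidean norms $|\cdot|_0,\dots,|\cdot|_J$ on $H'$ whose unit balls satisfy $\mathcal E_j\subset B(0,4^{j-J}\lambda)$. Start with $|x|_0:=4^J\|x\|/\lambda$.

Suppose that $|\cdot|_j$ is given and $j<J$. Call $x\in H'$ with $|x|_j=1$ \emph{regular} if there is $g\in\mathcal E_j$ with $|x-g|_j\le\frac18$ such that $4sg$ is an $\varepsilon$-period for all $|s|\le1$.

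Any family $x_1,\dots,x_m$ which is orthonormal for $|\cdot|_j$ contains a regular vector. Indeed, apply Lemma \ref{local} to the map given by $Le_i:=4x_i$. As $\sum_i\dist(e_i,V)^2\le r$, some $e_i$ is within $\frac18$ of its projection $v$ to $V$. Then $g:=Lv/4$ shows that $x_i$ is regular.

Let $H_j\subset H'$ be the orthogonal complement of a maximal orthonormal family of vectors which are not regular. It has codimension less than $m$ in $H'$, and all its unit vectors are regular. Let $P_j$ be the projection onto $H_j$. Here orthogonality always refers to $|\cdot|_j$. Define
$$|x|_{j+1}^2:=\tfrac1{16}|P_jx|_j^2+4|x-P_jx|_j^2.$$
Then $\mathcal E_{j+1}\subset4\mathcal E_j$. If $x\in\mathcal E_{j+1}$, then $P_jx$ is within $|\cdot|_j$-distance $\frac12$ of an $\varepsilon$-period lying in $4\mathcal E_j$, and $|x-P_jx|_j\le\frac12$. So $x$ is the sum of that period and an element of $\mathcal E_j$.

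By induction, each $x\in\mathcal E_J$ can be written as $g_1+\dots+g_J+x_0$, where $x_0\in\mathcal E_0$, the $g_j$ are $\varepsilon$-periods, and $\sum_j\|g_j\|\le4\lambda/3\le1$. Hence
$$\Phi(g_1+\dots+g_J)\ge1-J\varepsilon>0,$$
and $x\in A_{[6]}$ by \eqref{crit} and \eqref{start}. Finally, $H:=\bigcap_jH_j$ has codimension at most $d^C$ in $\R^n$, and $|x|_J=\|x\|/\lambda$ for $x\in H$.
\end{proof}

\section{Which random vectors does a sum absorb?}\label{coarse}

\subsection{Gaussian and log-concave vectors}
We rely on the following results.

\begin{thm}[{\cite[Theorem 1.1, Corollary 1.3, Proposition 3.3]{HST26}}]\label{hst}
\
\begin{enumerate}
\item If $X\preceq G$, then $X$ has the law of a sum of three standard Gaussian vectors, not necessarily independent.
\item If $B\subset\R^n$ is closed and $\gamma_n(B)>\frac56$, then $4(B+B+B)$ contains a symmetric convex body of measure at least $\frac12$.
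\item Let $X$ and $Y$ be centered, where $X$ takes finitely many values and $Y$ has a density. Suppose that $X\preceq\theta Y$ for some $\theta\in(0,1)$. Then there is a coupling with $\E[Y|X]=X$ in which each conditional law of $Y$ has a log-concave density with respect to the law of $Y$.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Corollary 1.2]{Van25}}]\label{vh}
There is a universal integer $k_*$ such that $X/k_*\preceq G$ for every centered $1$-subgaussian vector $X$.
\end{thm}

The representation below is the one behind the Lipschitz image lemma of \cite{Son26}. Similar estimates appear in \cite{EM20}.

\begin{lem}[Volatility]\label{vol}
Let $Y$ be $1$-uniformly log-concave. Then $Y=\E Y+\int_0^1\Gamma_t\,dB_t$ in law, where $B$ is a Brownian motion and the adapted symmetric matrices $\Gamma_t$ satisfy $0\le\Gamma_t\le\Id$. Moreover, with $\Theta_t:=\Id-\Gamma_t$,
$$\E\Theta_t^2\le\Id-\Cov Y\quad\text{and}\quad\int_0^1\E\Tr\Theta_t^2\,dt=W_2^2(Y-\E Y,G)\le2\Ent(Y).$$
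\end{lem}
\begin{proof}
Let $T$ be the Brenier map from $\gamma_n$ to the law of $Y$. Caffarelli's theorem \cite{Caf00} states that $0\le\nabla T\le\Id$. It\^o's formula represents $T(B_1)$ as claimed, with the martingale $\Gamma_t:=\E[\nabla T(B_1)\,|\,B_t]$. Since $\Gamma_t^2\le\Gamma_t$, we have $\Cov Y=\int_0^1\E\Gamma_t^2\,dt\le\Gamma_0$. So
$$\E\Theta_t^2\le\E\Theta_t=\Id-\Gamma_0\le\Id-\Cov Y.$$
By It\^o's isometry, the integral in the statement equals $\E\|T(B_1)-\E Y-B_1\|^2$. This is $W_2^2(Y-\E Y,G)$, which is at most $W_2^2(Y,G)\le2\Ent(Y)$.
\end{proof}

\subsection{Superposition of vectors with small covariance}
We first show that a log-concave vector of moderate entropy can still carry a subgaussian vector of very small covariance. The point is that the factor $\frac18$ below does not depend on the entropy.

\begin{lem}[Embedding]\label{embed}
Let $Y$ be centered and $1$-uniformly log-concave, with a positive density and finite entropy $\Ent(Y)$. Let $Z\preceq G$ satisfy $\Cov Z\le\tau^3\Id$, where $0<\tau\le1$. Then there is a coupling with
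$$\E\big\|\E[Y|Z]-Z/8\big\|^2\le2\tau\Ent(Y).$$
\end{lem}
\begin{proof}
We build a subspace $V$ one direction at a time, starting from $\{0\}$. Write $P_V$ for the orthogonal projection onto $V$. As long as some unit vector $u\perp V$ satisfies
$$\E\Var(\langle Y,u\rangle\,|\,P_VY)<1-\tau,$$
add $u$ to $V$. All the conditional laws are $1$-uniformly log-concave, so their variances are at most $1$. A law on $\R$ with variance $s\le1$ has relative entropy at least $(s-1-\log s)/2\ge(1-s)^2/4$. By the chain rule and Jensen's inequality, the process stops with
\begin{equation}\label{dimV}
\dim V\le4\Ent(Y)/\tau^2.
\end{equation}

Let $P:=\Id-P_V$. Apply Lemma \ref{vol} in $V^\perp$ to the law of $PY$ given $P_VY$, choosing the Brenier maps measurably. This gives
$$Y=Y_0+\int_0^1\Gamma_t\,dB_t,\qquad Y_0:=\E[Y|P_VY],$$
where $B$ is a Brownian motion in $V^\perp$ independent of $P_VY$. By the stopping rule and the chain rule, the operators $Q_t:=\E\Theta_t^2$ on $V^\perp$ satisfy
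\begin{equation}\label{Q}
Q_t\le\tau\Id,\qquad\int_0^1\Tr Q_t\,dt\le2\Ent(Y).
\end{equation}

Take an independent copy $(Y',Y_0',B',\Gamma',\Theta')$ of this construction. Let $\Pi_t$ be the projection onto the span of the eigenvectors of $\Gamma_t^2+\Gamma_t'^2$ in $V^\perp$ with eigenvalue at most $\frac1{16}$. A unit vector $v$ in the range of $\Pi_t$ has $\|\Gamma_tv\|,\|\Gamma'_tv\|\le\frac14$, and so $\langle\Theta_tv,\Theta'_tv\rangle\ge\frac13$. Summing squares over an orthonormal basis of that range,
$$\Tr\Pi_t\le9\|\Theta_t\Theta_t'\|_{HS}^2=9\Tr(\Theta_t^2\Theta_t'^2).$$
By independence, $\E\Tr\Pi_t\le9\Tr Q_t^2\le9\tau\Tr Q_t$. Let $B''$ be a third independent Brownian motion in $V^\perp$, and put $R:=\frac14\int_0^1\Pi_t\,dB''_t$. By \eqref{Q},
$$\E\|R\|^2\le2\tau\Ent(Y).$$

The vector $Y+Y'+R$ is the endpoint of a martingale $N_t$ which starts at the centered vector $Y_0+Y_0'$ and moves parallel to $V^\perp$. Its quadratic variation has density
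$$\Gamma_t^2+\Gamma_t'^2+\Pi_t/16\ge P/16.$$
Given a convex Lipschitz function $f$, the function $u(t,x):=\E f(x+\sqrt{1-t}\,PG/4)$ is convex in $x$. So $u(t,N_t)$ is a submartingale by It\^o's formula, and $\E f(N_1)\ge\E u(0,N_0)\ge u(0,0)$. Therefore
$$PZ/4\preceq PG/4\preceq Y+Y'+R.$$

Choose a coupling with $\E[Y+Y'+R\,|\,Z]=PZ/4$. Let $\tilde Y$ be $Y$ or $Y'$ according to an independent fair coin. It has the law of $Y$, and
$$\E[\tilde Y|Z]-Z/8=-P_VZ/8-\E[R|Z]/2.$$
By \eqref{dimV}, $\E\|P_VZ\|^2\le4\tau\Ent(Y)$, and the lemma follows.
\end{proof}

In general, a sum of $M$ independent copies of a vector $Z\preceq G$ is only dominated by $\sqrt M\,G$. When the covariance is small enough, the factor $\sqrt M$ disappears, up to a bounded error.

\begin{lem}[Superposition]\label{super}
Let $M\ge1$ be an integer and let $\Delta\ge1$. Let $Z\preceq G$ satisfy $\E\|Z\|^2\le\Delta$ and $\Cov Z\le(M^3\Delta)^{-3}\Id$. If $Z_1,\dots,Z_M$ are independent copies of $Z$, then there is a coupling with a vector $X\preceq G$ such that
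$$\E\Big\|\frac{Z_1+\dots+Z_M}{32}-X\Big\|^2\le1.$$
\end{lem}
\begin{proof}
Conditional expectations of $Z$ on finite partitions satisfy the same hypotheses and approximate $Z$ in $L^2$. So it is enough to prove the bound $\frac14$ when $Z$ takes finitely many values.

Put $\tau:=(M^3\Delta)^{-1}$ and $s_j^2:=1+j/M$. We construct the vectors $Z_j$ in turn, together with vectors $G_j\sim\mathcal N(0,s_j^2\Id)$. We maintain the property that, given $\mathcal F_j:=\sigma(Z_1,\dots,Z_j)$, the law of $G_j$ is $s_j^{-2}$-uniformly log-concave. Write
$$X_j:=\E[G_j|\mathcal F_j],\qquad a_j:=\E\|X_j\|^2.$$
We start with $G_0:=G$ and $X_0=0$.

At step $j$, obtain $G_j$ by adding to $G_{j-1}$ an independent vector of law $\mathcal N(0,\Id/M)$. Condition on an atom of $\mathcal F_{j-1}$. Then $Y:=(G_j-X_{j-1})/s_j$ is centered and has a positive density. It is $1$-uniformly log-concave by Pr\'ekopa's theorem.

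To bound its entropy, put $b:=\Tr\big(s_{j-1}^2\Id-\Cov(G_{j-1}|\mathcal F_{j-1})\big)$. The law of total variance gives $\E b=a_{j-1}$. By Lemma \ref{vol} and scaling, the conditional law of $G_{j-1}-X_{j-1}$ is within $W_2$-distance $\sqrt b$ of $\mathcal N(0,s_{j-1}^2\Id)$. Two Gaussian laws with covariance $\Id/M$ and centers $x,x'$ have relative entropy $M\|x-x'\|^2/2$. By convexity of relative entropy,
$$\Ent(Y)\le Mb/2.$$

Lemma \ref{embed} provides a function $m(Z)\preceq Y$ with $\E\|m(Z)-Z/8\|^2\le\tau Mb$. Apply Theorem \ref{hst}(3) to $m(Z)/(2s_j)$ and $Y$. Then sample $Z$ given $m(Z)$, independently of $Y$, and call the result $Z_j$. On each atom of $\mathcal F_{j-1}$, the vector $Z_j$ has the law of $Z$, so it is independent of $\mathcal F_{j-1}$. The conditional laws of $G_j$ given $\mathcal F_j$ are uniformly log-concave as required, and $X_j-X_{j-1}=m(Z_j)/2$.

The errors $e_j:=X_j-X_{j-1}-Z_j/16$ are martingale differences, and
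$$\E\|e_j\|^2\le\tau Ma_{j-1}/4.$$
Hence $a_j\le(1+1/M)a_{j-1}+\Delta$, which gives $a_j\le3M\Delta$ for all $j\le M$. It follows that
$$\sum_j\E\|e_j\|^2\le\tfrac34\tau M^3\Delta\le1.$$
Finally $X_M\preceq\sqrt2\,G\preceq2G$, and we take $X:=X_M/2$.
\end{proof}

\subsection{Absorption}
Set $k_0:=32k_*$, with $k_*$ as in Theorem \ref{vh}.

\begin{lem}[Absorption]\label{absorb}
There is a universal constant $C_0$ such that the following holds. Let $\Delta\ge2$, and let $A\subset\R^n$ be compact with $\gamma_n(A)\ge e^{-\Delta}$. Let $h$ be a $1$-subgaussian vector with
$$\|h\|^2\le\Delta\text{ almost surely}\quad\text{and}\quad\E[hh^T]\le\Delta^{-C_0}\Id.$$
Then $\dist(h/k_0,A_{[4]})\le1/\Delta$ with positive probability.
\end{lem}
\begin{proof}
Let $M:=\lceil C_2\Delta^5\rceil$, where $C_2$ is a large constant. We choose $C_0$ large in terms of $C_2$. Let $v_1,\dots,v_M$ be independent copies of $h/k_0$. Let $\omega=(\omega_1,\dots,\omega_M)$ be uniform on $[-\frac12,\frac12]^M$ and independent of them.

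Each vector $32\omega_iv_i$ is centered, and it is dominated by $G$ in the convex order by Theorem \ref{vh}. Lemma \ref{super} shows that $S:=\sum_i\omega_iv_i$ is within $L^2$-distance $1$ of some $X\preceq G$. By Theorem \ref{hst}(1) and \eqref{conc}, there is a universal constant $C_1$ with
\begin{equation}\label{near}
\dist(S,A_{(3)})\le C_1\sqrt\Delta
\end{equation}
with probability at least $0.9$. In addition,
$$\E\sum_{i\ne j}\langle v_i,v_j\rangle^2\le M^2\Delta^{1-C_0}\le0.1.$$
So with positive probability over $v_1,\dots,v_M$, both of the following hold:
\begin{itemize}
\item their Gram matrix has operator norm at most $\Delta+1\le2\Delta$;
\item the bound \eqref{near} holds for a set of $\omega$ of probability at least $\frac12$.
\end{itemize}
Fix such vectors. It suffices to show that one of them is within $1/\Delta$ of $A_{[4]}$.

Let $G$ be independent of $\omega$. If $S=u+e$ with $u\in A_{(3)}$, then $S+G\in A_{(4)}$ whenever $G\in A-e$. So \eqref{shift} and \eqref{near} give
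$$\PP[S+G\in A_{(4)}]\ge e^{-C_3\Delta},$$
where $C_3$ does not depend on $C_2$. Define
$$g(\omega,w):=\dist\Big(\sum_i\omega_iv_i+w,\ A_{(4)}\Big),\qquad\beta:=\frac12\sqrt{\frac M{2\Delta}},\qquad f:=e^{-\beta g}.$$
Integrals below are taken over $(\omega,w)$, with $w$ standard Gaussian. We have $\int f\ge e^{-C_3\Delta}$.

The function $g$ is $\sqrt{2\Delta}$-Lipschitz in $\omega$. Hence $\sum_i|\partial_{\omega_i}f|\le\beta\sqrt{2\Delta M}\,f$ almost everywhere, and some index $i$ satisfies
$$\int|\partial_{\omega_i}f|\le\frac12\int f.$$
Fix all the variables except $\omega_i$. The minimum of $f$ on the resulting segment is at least $\int f\,d\omega_i-\int|\partial_{\omega_i}f|\,d\omega_i$. Averaging over the other variables, we find a segment on which $f\ge e^{-C_3\Delta-1}$ throughout.

The two ends of this segment give two points of $\R^n$ which differ by exactly $v_i$, each within $(C_3\Delta+1)/\beta$ of $A_{(4)}$. Therefore
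$$\dist(v_i,A_{[4]})\le4(C_3\Delta+1)\sqrt{2\Delta/M}\le1/\Delta,$$
provided that $C_2$ is large enough.
\end{proof}

\section{How convex are sums of small sets?}\label{end}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By inner regularity, and after replacing $d$ by $2d$, we may assume that $A$ is compact. We first find $H$ and $K$ with $K\subset A_{[q_0]}$ for a universal integer $q_0$.

\emph{Choice of the subspace.} Theorem \ref{ball} gives a subspace $H_0$ of codimension at most $d^C$ and a radius $\lambda\ge d^{-C}$ with
\begin{equation}\label{fix}
B(0,\lambda)\cap H_0\subset A_{[6]}.
\end{equation}
By Fubini's theorem, some section $A_0:=(A-z_0)\cap H_0$ has $\gamma_{H_0}(A_0)\ge e^{-d}$. Put $U:=(A_0)_{[4]}$, a subset of $A_{[4]}\cap H_0$. Set
$$\Delta:=\max\{200(d+1),\ 20k_0/\lambda\},\qquad\delta:=\Delta^{-C_0},$$
$$\mathcal S:=\{x\in H_0;\ \dist(x/k_0,U)>1/\Delta\}.$$
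Call a random vector an \emph{obstacle} if it is $1$-subgaussian and takes its values in $\mathcal S\cap B(0,\sqrt\Delta)$. Lemma \ref{absorb}, applied to $A_0$ in $H_0$, says that no obstacle $h$ satisfies $\E[hh^T]\le\delta\Id$.

Choose a maximal family $V_1,\dots,V_p$ of mutually orthogonal subspaces of $H_0$ such that each has dimension at most $\Delta/\delta$ and supports an obstacle. If $p\ge1$, the uniform mixture of these obstacles is an obstacle with $\E[hh^T]\le(\Delta/p)\Id$. So $p<\Delta/\delta$. Let $H$ be the orthogonal complement of $V_1\oplus\dots\oplus V_p$ in $H_0$. Its codimension in $\R^n$ is at most $d^C$. By maximality, no subspace of $H$ of dimension at most $\Delta/\delta$ supports an obstacle.

\emph{A subgaussian error.} The supremum over $z\in\R^n$ of $\gamma_H((A-z)\cap H)$ is at least $e^{-d}$. Choose $z$ so that $A_1:=(A-z)\cap H$ attains at least half of this supremum. Let $G$ now be standard Gaussian in $H$, and let $Y$ have the law of $G$ conditioned on $A_1$. For $v\in H$,
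$$\E e^{\langle v,Y\rangle}=e^{\|v\|^2/2}\,\frac{\gamma_H(A_1-v)}{\gamma_H(A_1)}\le2e^{\|v\|^2/2}.$$
By Talagrand's inequality, we can couple $G$ and $Y$ so that $h:=G-Y$ satisfies $\E\|h\|^2\le2(d+1)$. For $\|v\|\le1$, the previous display gives
\begin{equation}\label{tail}
\PP[|\langle h,v\rangle|\ge t]\le6e^{-t^2/8}.
\end{equation}
The event $\mathcal A:=\{\|h\|^2\le\Delta\}$ has probability at least $0.99$.

\emph{Absorbing the error.} Let $V\subset H$ be spanned by the eigenvectors of $\E[hh^T]$ with eigenvalue larger than $\delta$. Then $\dim V\le\Delta/\delta$. Write $h=10(h'+h'')$ with $h'\in V$ and $h''\perp V$. By \eqref{tail}, both $h'$ and $h''$ remain $1$-subgaussian after conditioning on any event of probability at least $0.01$.

If $\mathcal A\cap\{h'\in\mathcal S\}$ had probability at least $0.01$, conditioning on it would give an obstacle in $V$. If $\mathcal A\cap\{h''\in\mathcal S\}$ had probability at least $0.01$, conditioning on it would give an obstacle with second moment matrix at most $\delta\Id$. Both are impossible. So with probability at least $0.97$, neither $h'$ nor $h''$ lies in $\mathcal S$. In that case, by \eqref{fix},
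$$h\in10k_0(U+U)+\big(B(0,20k_0/\Delta)\cap H_0\big)\subset A_{[k_1]},\qquad k_1:=80k_0+6.$$

Since $G=Y+h$, the compact set $A_2:=H\cap(A-z+A_{[k_1]})$ has $\gamma_H(A_2)\ge0.97$. Theorem \ref{hst}(2) gives a symmetric compact convex set $K\subset(A_2)_{(12)}$ with $\gamma_H(K)\ge\frac12$. (If $H=\{0\}$, take $K=\{0\}$.) Hence
$$K\subset K-K\subset A_{[q_0]},\qquad q_0:=12+24k_1.$$

\emph{From differences to sums.} Let $G',G''$ be independent standard Gaussian vectors in $\R^n$. Then $(G'-G'')/\sqrt2$ is standard Gaussian and independent of $(G'+G'')/2$. So for some $y\in\R^n$, the symmetric compact set
$$B:=\{w;\ y+w/\sqrt2\in A\text{ and }y-w/\sqrt2\in A\}$$
has $\gamma_n(B)\ge e^{-2d}$. Apply what we have proved to $B$. This gives $H$ and $K$ with $K\subset B_{[q_0]}=B_{(2q_0)}$. Since $B/\sqrt2\subset A-y$,
$$K\subset K/\sqrt2+K/\sqrt2\subset A_{(4q_0)}-4q_0y.$$
The theorem holds with $q:=4q_0$.
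\end{proof}

\subsection{Balanced sets}

\begin{proof}[Proof of Corollary \ref{balanced}]
Take $q,H,K$ from Theorem \ref{main}. As $A=-A$, we have $K\subset K-K\subset A_{(2q)}$.

The set $A+A=A-A$ is balanced. So if $v\notin A+A$, every line parallel to $v$ meets $A$ in a set of diameter at most $\|v\|$, which forces $\gamma_n(A)\le\|v\|/\sqrt{2\pi}$. Thus $B(0,e^{-d})\subset A+A$.

It follows that $A_{(2q+2)}$ contains the symmetric convex body $K+(B(0,e^{-d})\cap H^\perp)$. If $r:=\dim H^\perp$ is positive, this body has measure at least
$$\frac12\Big(\frac{e^{-d}}{3\sqrt r}\Big)^r\ge\exp(-d^C).$$
If $r=0$, its measure is at least $\frac12$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{infinite}]
Let $\pi_n$ be the projection to the first $n$ coordinates. The set $\pi_n(A)$ is compact and balanced, and its measure is at least $\gamma_\infty(A)$. Corollary \ref{balanced} gives convex bodies $K_n\subset\pi_n(A_{(q)})$ with $\gamma_n(K_n)\ge b$, where $b>0$ does not depend on $n$.

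Choose a product $Q$ of compact intervals with $\gamma_\infty(Q)\ge1-b/2$. The sets $Q\cap\pi_n^{-1}(K_n)$ are compact and convex, and have measure at least $b/2$. As $Q$ is compact and metrizable, a subsequence converges in the Hausdorff metric to a compact convex set $K$ with $\gamma_\infty(K)\ge b/2$. For each $m$ we have $\pi_m(K)\subset\pi_m(A_{(q)})$. Since $A_{(q)}$ is compact, $K\subset A_{(q)}$.
\end{proof}

\subsection{Further discussions}

\subsubsection{The codimension is not linear}
In $\mathbb F_2^n$, the polynomial Bogolyubov conjecture predicts codimension $O(d)$; see \cite{HKL26}. The literal Gaussian analogue is false, already for cubes.

\begin{prop}[Cubes]\label{cube}
For each integer $q\ge1$ there are arbitrarily large $d$, and sets $A$ with $\gamma_n(A)\ge e^{-d}$, such that any subspace $H$ as in Theorem \ref{main} has codimension at least $d^{1+c/q^2}$. Here $c>0$ is universal.
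\end{prop}
\begin{proof}
Suppose that $\dim H\ge n/2$, and let $v_i$ be the projection of $e_i$ to $H$. Since $\sum_i\|v_i\|^2\ge n/2$, at least $n/3$ indices have $\|v_i\|\ge\frac12$. For such an index, the identity $\sum_j\langle v_j,v_i\rangle^2=\|v_i\|^2$ shows that at most $16$ indices $j$ have $\|v_j-v_i\|\le\frac14$. So at least $n/48$ of the $v_i$ are $\frac14$-separated. By Sudakov's inequality and Gaussian concentration, the median of $\|\cdot\|_\infty$ under $\gamma_H$ exceeds $c_1\sqrt{\log n}$ for large $n$, where $c_1\in(0,1)$ is universal.

Take $A:=[-R,R]^n$ with $R:=c_1\sqrt{\log n}/q$. For large $n$, we have $\gamma_n(A)\ge e^{-d}$ with $d:=2n^{1-c_1^2/(2q^2)}$. A symmetric set with a translate in $A_{(q)}$ lies in $[-qR,qR]^n$. Hence any admissible $H$ has codimension larger than $n/2$, which is at least $d^{1+c/q^2}$ for large $n$.
\end{proof}

\subsubsection{Polynomial bounds}
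Cubes are convex, so they are no obstruction to a stronger form of Corollary \ref{balanced}. Slabs only show that one cannot ask for more than $\gamma_n(K)\ge qe^{-d}$. We leave the following question open.

\begin{prob}[Polynomial convexity]
Does Corollary \ref{balanced} hold with $\gamma_n(K)\ge e^{-Cd}$?
\end{prob}

By Proposition \ref{cube}, a proof could not go through a convex set of measure $\frac12$ in a subspace. The case where $d$ is comparable to $n$ is the one relevant to log-concave measures in the Riemannian convexity problem of \cite{Son26}. Our bounds give no information in that range.

\end{document}
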